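# Upper semicontinuity of plurisubharmonic functions is automatic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a function on an open subset of $\mathbb C^N$ that is subharmonic on every complex line is upper semicontinuous, hence plurisubharmonic. Upper semicontinuity already follows from subharmonicity in a Borel set of directions of Hausdorff dimension greater than $2N-3$, and this threshold is sharp. The proof also covers the real, quaternionic and classical calibrated versions of plurisubharmonicity. In the opposite direction, we construct a function that is harmonic in one variable and subharmonic in the other but is not subharmonic, answering a question of Wiegerinck and Zeinstra.

## 1. Introduction

Throughout, subharmonic functions take values in $[-\infty,\infty)$, are upper semicontinuous, and may be identically $-\infty$. A function $u$ on an open set $\Omega\subset\mathbb C^N$ is *plurisubharmonic* if

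1. $u$ is upper semicontinuous, and
2. $u|_{\Omega\cap L}$ is subharmonic for every complex line $L$.

Does (2) imply (1)? Lelong [Le] proved in 1945 that it does if $u$ is locally bounded above. His theorem uses only lines parallel to the coordinate axes. For such separately subharmonic functions, the theorem was extended by Avanissian [Av] and Arsove [Ar]. Armitage and Gardiner [AG] showed that local integrability of a suitable power of $\log^+u$ suffices.

Without a growth hypothesis, Wiegerinck [W] showed that separately subharmonic functions need not be locally bounded above. Kalantar [K1] recently proved that the set where local boundedness fails is nowhere dense, and is empty if it is pluripolar. The question itself is recorded as open by Kosiński, Martel and Ransford [KMR], and it motivated their uniform boundedness principle. We answer it.

**Theorem A.** *Let $\Omega\subset\mathbb C^N$ be open. If $u:\Omega\to[-\infty,\infty)$ is subharmonic on $\Omega\cap L$ for every complex line $L$, then $u$ is upper semicontinuous, and hence plurisubharmonic.*

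No measurability or boundedness is assumed. Theorem A is a special case of a real-variable theorem.

Let $2\le p<n$, and let $E$ be a set of $p$-dimensional linear subspaces of $\mathbb R^n$. Call $u$ *$E$-subharmonic* on an open set $\Omega$ if it is subharmonic on $\Omega\cap(x+V)$ for all $x\in\mathbb R^n$ and $V\in E$. Write $P_V$ and $\pi_V$ for the orthogonal projections onto $V$ and $V^\perp$. Call $E$ *spread* if some Borel subset of $E$ carries a probability measure $\nu$ such that, for constants $A$ and $\beta>p-1$,

$$
\nu\{V:|P_V\xi|\le r\}\le Ar^\beta\qquad(|\xi|=1,\ r>0).\tag{1.1}
$$

**Theorem B.** *Let $E$ be spread and let $\Omega\subset\mathbb R^n$ be open.*

(i) *Every $E$-subharmonic function on $\Omega$ is upper semicontinuous.*

(ii) *If a family of $E$-subharmonic functions is locally uniformly bounded above on each set $\Omega\cap(x+V)$, $V\in E$, then it is locally uniformly bounded above on $\Omega$.*

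For complex lines this gives the exact dimension threshold.

**Theorem C.** *Let $N\ge2$.*

(i) *If $E\subset\mathbb P^{N-1}(\mathbb C)$ is a Borel set of Hausdorff dimension greater than $2N-3$, then every $E$-subharmonic function is upper semicontinuous.*

(ii) *For the real hypersurface $E=\{[\theta]:\operatorname{Im}(\theta_1\bar\theta_2)=0\}$, which has dimension $2N-3$, there is an $E$-subharmonic function on a convex domain that is not locally bounded above.*

A companion problem, posed by Wiegerinck and Zeinstra [WZ], asks whether a function $u(z,w)$ that is harmonic in $z$ and subharmonic in $w$ must be subharmonic. The answer is yes if $u$ has a locally integrable minorant [Ar], or if each $u(z,\cdot)$ is $C^2$ (Kołodziej and Thorbiörnson [KT]). In general $u$ is subharmonic off a product of two closed nowhere dense sets (Cegrell and Sadullaev [CS]), and it is subharmonic everywhere if the second set is polar [K2]. The title of the 2009 preprint [P] asserts a positive answer, but later work, including [K2], treats the problem as open. The answer is negative.

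**Theorem D.** *There is a function $u:\mathbb C\times\mathbb C\to\mathbb R$ such that every $u(\cdot,w)$ is harmonic, every $u(z,\cdot)$ is subharmonic and locally Lipschitz, and $u$ is not locally bounded above. In particular, $u$ is not subharmonic.*

Adding dummy variables gives such a function on $\mathbb R^m\times\mathbb R^n$ for all $m,n\ge2$.

Finally, we remove the continuity hypothesis from the uniform boundedness principle of [KMR], answering their Question 4.2.

**Theorem E.** *Let $D\subset\mathbb C^N$ and $G\subset\mathbb C^M$ be domains. If a family of plurisubharmonic functions on $D\times G$ is locally uniformly bounded above on every slice $D\times\{w\}$ and every slice $\{z\}\times G$, then it is locally uniformly bounded above.*

**Idea of the proof of Theorem A.** If $u(x_0)>\lambda$, then $\{u>\lambda\}$ meets every small circle centred at $x_0$ in every complex line through $x_0$. So this set has dimension at least $2N-1$, with bounds independent of $u$ and $\lambda$. A projection estimate shows that it meets a set of complex lines of measure at least $c>0$. But $u$ is locally bounded above on each line, so that measure must tend to zero as $\lambda\to\infty$.

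Our projection estimate uses the Fourier method of Kaufman and Falconer for Marstrand's theorem (see [M]). For small sets of directions we iterate it, gaining a fixed amount of dimension at each step.

## 2. Measurability

Part (b) of the next lemma is due to Lelong and Avanissian. For part (a), compare [Ar, Lemma 1]; we follow the averaging method of Davies [D].

**Lemma 2.1.** *Let $u$ be subharmonic in each variable on a product $X_1\times\dots\times X_m$ of open Euclidean balls.*

(a) *The function $u$ is Borel measurable.*

(b) *If $u$ is locally bounded above, it is upper semicontinuous.*

*Proof.* (a) Let $\mathcal C_m$ be the class of bounded real functions on such a product all of whose partial functions $g$, obtained by fixing all variables but one, have two properties:

- $g$ is upper semicontinuous;
- every point $x$ is a Lebesgue point, meaning that the mean of $|g-g(x)|$ over $B(x,r)$ tends to $0$ with $r$.

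For a finite subharmonic function $g$, the mean of $|g-g(x)|$ is at most twice that of $(g-g(x))^+$, which tends to $0$. Hence the truncations $\min(\max(u,-L),L)$ belong to $\mathcal C_m$. It suffices to show that members of $\mathcal C_m$ are Borel.

First, every $f\in\mathcal C_2$ is Lebesgue measurable. For open $W\subset X_2$ put $f_W(x)=\sup_{y\in W}f(x,y)$. Each point of $S=\{f_W>c\}$ is a density point of a Borel subset of $S$ of the form $\{f(\cdot,y)>c\}$. Choose a Borel set $S_0\subset S$ of maximal measure. Every point of $S$ is then a density point of $S_0$, so $S\setminus S_0$ is null. Thus $f_W$ is measurable. By upper semicontinuity in $y$, we have $f(x,y)=\inf_{W\ni y}f_W(x)$, where $W$ runs through a countable base. So $f$ is measurable.

Now use induction on $m$, the case $m=1$ being clear. Write $f=f(x,y)$, where $y$ is the last variable. For $y$ in a ball compactly contained in $X_m$ and small $r$, let $f_r(x,y)$ be the mean of $f(x,\cdot)$ over $B(y,r)$. This is continuous in $y$.

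For fixed $y$, we have $f_r(\cdot,y)\in\mathcal C_{m-1}$. Indeed, separate upper semicontinuity follows from Fatou's lemma. The Lebesgue point property follows from dominated convergence and Fubini's theorem, which applies by the measurability of members of $\mathcal C_2$. Thus $f_r$ is Borel in $x$ and continuous in $y$, hence jointly Borel. So is $f=\lim_k f_{1/k}$.

(b) Replacing $u$ by $\max(u,-L)$ and later letting $L\to\infty$, we may assume that $u$ is locally bounded. Its mean $M_r(x)$ over $\prod_jB(x_j,r_j)$ is continuous in $x$ and is at least $u(x)$. Hence $\limsup_{x'\to x}u(x')\le M_r(x)$. Let $r_1,\dots,r_m$ tend to $0$ one after another. By dominated convergence, the iterated limit of $M_r(x)$ is $u(x)$. ∎

**Lemma 2.2.** *If $E$ is spread, every $E$-subharmonic function $u$ is Borel. If $u$ is also locally bounded above, it is upper semicontinuous.*

*Proof.* By (1.1), no unit vector is orthogonal to all members of $E$. Choose $V_1,\dots,V_m\in E$ spanning $\mathbb R^n$. The function
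$$(v_1,\dots,v_m)\mapsto u(x_0+v_1+\dots+v_m)$$
is separately subharmonic near $0$ in $V_1\times\dots\times V_m$. Apply Lemma 2.1 and compose with a linear right inverse of the sum map. ∎

## 3. Projections of superlevel sets

Fix a spread set $E$ and a measure $\nu$ as in (1.1). We may assume that $E$ is Borel. For $S\subset V^\perp$, let $|S|$ be its $(n-p)$-dimensional measure.

**Proposition 3.1.** *There is $c>0$, depending only on $n,p,A,\beta$, with the following property. If $u$ is $E$-subharmonic on $B(x_0,1)$ and $u(x_0)>\lambda$, then $T=\{x\in B(x_0,1):u(x)>\lambda\}$ satisfies*
$$\int|\pi_VT|\,d\nu(V)\ge c.$$

The integral is well defined. The set $T$ is Borel by Lemma 2.2. For $V\in E$, the submean inequality shows that $y+V$ meets $T$ exactly when $T\cap(y+V)$ has positive $p$-dimensional measure. By Fubini's theorem this is a Borel condition on $(V,y)$.

*Proof.* Take $x_0=0$. We shall construct a probability measure on $T$ whose projections have controlled $L^2$ densities.

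We may assume $A\ge1$, so that (1.1) persists when $\beta$ is decreased. Thus we may take $\beta>p-1$ irrational. Put
$$\alpha_j=n-j(\beta-p+1)\qquad(j\ge0).$$
No $\alpha_j$ equals $\beta$. Let $m$ be the least index with $\alpha_m<\beta$, and put $\rho=1/(m+1)$. All constants $C$ below depend only on $n,p,A,\beta$.

Write $\gamma(x)=e^{-\pi|x|^2}$ and $\hat\mu(\xi)=\int e^{-2\pi ix\cdot\xi}\,d\mu(x)$. For a probability measure $\mu$ on $B(0,1)$ and $R\ge2$, define
$$
I(\mu,R)=R^n\iint\gamma(R(x-y))\,d\mu(x)d\mu(y)=\int_{\mathbb R^n}|\hat\mu(\xi)|^2\gamma(\xi/R)\,d\xi,
$$
$$
J_V(\mu,R)=R^{n-p}\iint\gamma(R\pi_V(x-y))\,d\mu(x)d\mu(y)=\int_{V^\perp}|\hat\mu(\xi)|^2\gamma(\xi/R)\,d\xi.
$$

**Step 1: projection.** We claim that if $I(\mu,R)\le CR^{\alpha_j}$ for all $R\ge2$, where $0\le j\le m$, then
$$
\int J_V(\mu,R)\,d\nu(V)\le
\begin{cases}CR^{\alpha_j-\beta},&j<m,\\ C,&j=m.\end{cases}\tag{3.1}
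$$

For $x,y\in B(0,1)$ we have $\gamma(P_V(x-y))\ge e^{-4\pi}$. The Fourier transform of $R^{n-p}\gamma(R\pi_Vx)\gamma(P_Vx)$ is
$$
\gamma(\pi_V\xi/R)\,\gamma(P_V\xi)=\gamma(\xi/R)\,e^{-\pi(1-R^{-2})|P_V\xi|^2}\le\gamma(\xi/R)\,e^{-|P_V\xi|^2}.
$$
Therefore
$$
J_V(\mu,R)\le e^{4\pi}\int_{\mathbb R^n}|\hat\mu(\xi)|^2\gamma(\xi/R)\,e^{-|P_V\xi|^2}\,d\xi.
$$
By (1.1),
$$
\int e^{-|P_V\xi|^2}d\nu(V)=\int_0^\infty2te^{-t^2}\,\nu\{|P_V\xi|\le t\}\,dt\le C(1+|\xi|)^{-\beta}.
$$
The assumption on $I$ gives $\int_{|\xi|\le t}|\hat\mu|^2\le Ct^{\alpha_j}$ for $t\ge2$. Splitting $\mathbb R^n$ into the unit ball and dyadic shells, we obtain
$$
\int J_V(\mu,R)\,d\nu(V)\le C+C\sum_{l\ge0}2^{l(\alpha_j-\beta)}e^{-\pi4^l/R^2}.
$$
This gives (3.1), since $\alpha_j>\beta$ for $j<m$ and $\alpha_m<\beta$.

**Step 2: spreading mass inside $T$.** Let $x\in T$ with $|x|<1-\rho$, let $V\in E$, and let $0<r<\rho$. Denote by $\sigma_{x,V,r}$ the uniform probability measure on the sphere of centre $x$ and radius $r$ in $x+V$. Since $u(x)>\lambda$, the submean inequality gives $\sigma_{x,V,r}(T)>0$. Define
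$$
\kappa_{x,V}(S)=\frac1\rho\int_0^\rho\frac{\sigma_{x,V,r}(S\cap T)}{\sigma_{x,V,r}(T)}\,dr.
$$
This is a probability measure carried by $T\cap(x+V)\cap B(x,\rho)$. It is a Borel kernel in $(x,V)$, because $\sigma_{x,V,r}$ depends weakly continuously on its parameters and $T$ is Borel.

Under $\kappa_{x,V}$, the distance from $x$ is uniformly distributed on $(0,\rho)$, however small the numbers $\sigma_{x,V,r}(T)$ may be. If $x'\in x+V$ and $|x'-x|=r$, then for every $y'\in\mathbb R^n$,
$$|P_V(x'-y')|\ge\big|r-|P_V(y'-x)|\big|.$$
Consequently
$$
\int\gamma(RP_V(x'-y'))\,d\kappa_{x,V}(x')\le\frac1\rho\int_{\mathbb R}e^{-\pi R^2t^2}dt=\frac1{\rho R}.\tag{3.2}
$$

For a probability measure $\mu$ carried by $T\cap B(0,1-\rho)$, put
$$\mu_V=\int\kappa_{x,V}\,d\mu(x),\qquad\mu'=\int\mu_V\,d\nu(V).$$
If $x'\in x+V$ and $y'\in y+V$, then
$$\gamma(R(x'-y'))=\gamma(R\pi_V(x-y))\,\gamma(RP_V(x'-y')).$$
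So (3.2) gives $I(\mu_V,R)\le\rho^{-1}R^{p-1}J_V(\mu,R)$. By Cauchy–Schwarz, $|\widehat{\mu'}|^2\le\int|\widehat{\mu_V}|^2d\nu$. Hence
$$
I(\mu',R)\le\rho^{-1}R^{p-1}\int J_V(\mu,R)\,d\nu(V).\tag{3.3}
$$

**Step 3: iteration.** Let $\mu_0$ be the unit mass at $0$, and set $\mu_{j+1}=\mu_j'$ for $j<m$. Each $\mu_j$ is carried by $T\cap\overline B(0,j\rho)$, so these measures are defined. We have $I(\mu_0,R)=R^{\alpha_0}$. Since $p-1+\alpha_j-\beta=\alpha_{j+1}$, induction using (3.1) and (3.3) gives $I(\mu_j,R)\le CR^{\alpha_j}$ for all $j\le m$.

Apply (3.1) with $j=m$ and let $R\to\infty$. By monotone convergence,
$$\int\!\int_{V^\perp}|\widehat{\mu_m}(\xi)|^2\,d\xi\,d\nu(V)\le C.$$
By Plancherel's theorem, for $\nu$-almost every $V$ the image of $\mu_m$ under $\pi_V$ has a density $h_V\in L^2(V^\perp)$, and $\int\|h_V\|_2^2\,d\nu\le C$. This probability density is carried by $\pi_VT$, so $1\le|\pi_VT|^{1/2}\|h_V\|_2$. Integrating and using Cauchy–Schwarz gives $1\le C\int|\pi_VT|\,d\nu$. ∎

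**Proof of Theorem B.** (ii) Suppose that the family is not uniformly bounded above in any neighbourhood of some point $a$. After rescaling, $\overline B(a,2)\subset\Omega$. Choose members $u_j$ and points $x_j\in B(a,1)$ with $u_j(x_j)>j$. Put
$$T_j=\{x\in B(x_j,1):u_j(x)>j\},\qquad S_k(V)=\bigcup_{j\ge k}\pi_VT_j.$$
Proposition 3.1 gives $\int|S_k(V)|\,d\nu\ge c$ for every $k$.

For $V\in E$ and $y\in V^\perp$, the family is uniformly bounded above on the compact set $(y+V)\cap\overline B(a,2)$. Thus $y\notin S_k(V)$ for large $k$. The sets $S_k(V)$ therefore decrease to the empty set, and they lie in a ball of radius $2$. Dominated convergence gives $\int|S_k(V)|\,d\nu\to0$, a contradiction.

(i) A subharmonic function is locally bounded above, so (ii) applies to the family $\{u\}$. Now use Lemma 2.2. ∎

**Proof of Theorem A.** We may assume $N\ge2$. Take $n=2N$, $p=2$, and the unitarily invariant probability measure $\nu$ on complex lines through $0$. For $V=\mathbb C\theta$ with $|\theta|=1$, we have $|P_V\xi|=|\langle\xi,\theta\rangle|$. For $|\xi|=1$ and $r\le1$,
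$$\nu\{|\langle\xi,\theta\rangle|\le r\}=1-(1-r^2)^{N-1}\le(N-1)r^2.$$
So (1.1) holds with $\beta=2>p-1$, and Theorem B applies. ∎

**Proof of Theorem C(i).** By Frostman's lemma [M], $E$ carries a probability measure with $\nu(B(\theta,r))\le Cr^s$ for some $s>2N-3$. For $r\le1$, the set $\{[\theta]:|\langle\xi,\theta\rangle|\le r\}$ lies within distance $Cr$ of a projective hyperplane, which has real dimension $2N-4$. It is therefore covered by $Cr^{4-2N}$ balls of radius $r$. Thus (1.1) holds with $\beta=s-2N+4>1$. ∎

**Corollary 3.2.** *Let $E\ne\emptyset$ be invariant under a compact subgroup of $O(n)$ that acts transitively on the unit sphere. Then every $E$-subharmonic function is upper semicontinuous.*

*Proof.* Fix $V_0\in E$ and let $\nu$ be the image of Haar measure under $g\mapsto gV_0$. We have $|P_{gV_0}\xi|=|P_{V_0}g^{-1}\xi|$, and $g^{-1}\xi$ is uniformly distributed on the sphere. So (1.1) holds with $\beta=p$. ∎

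This covers the standard Euclidean examples of geometric plurisubharmonicity in the sense of Harvey and Lawson [HL]: real $p$-planes, complex $k$-planes, quaternionic lines, and Lagrangian, special Lagrangian, associative, coassociative and Cayley planes.

## 4. Sharpness: proof of Theorem C(ii)

It suffices to treat $N=2$, since a function of $(z_1,z_2)$ alone then works in every dimension. Write $z=x+iy$ with $x,y\in\mathbb R^2$. The lines in question are
$$\zeta=s+it\ \longmapsto\ (x+se)+i(y+te),\qquad e\in S^1\subset\mathbb R^2.\tag{4.1}$$
We work on $\Omega=\{|x|^2<3/2\}$. We first construct $E$-subharmonic functions supported arbitrarily close to $\{y=0\}$.

Let $J$ be rotation by $\pi/2$ and write $x\wedge y=Jx\cdot y$. For $K>8$ put
$$a=x\cdot y,\qquad b=x\wedge y,\qquad\psi=|x|^2-K(a^2+b^4),$$
and let $Q=\{|x|^2\le3/2,\ \psi\ge1\}$. On $Q$ we have $|x|\ge1$ and $K(a^2+b^4)\le|x|^2-1\le1/2$. It follows that on $Q$,
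$$
|x|^2>2Kb^4,\qquad4b^2<1,\qquad|y|^2=\frac{a^2+b^2}{|x|^2}\le\frac1{2K}+\frac1{\sqrt{2K}}.\tag{4.2}
$$
In particular, $Q$ is compact. Direct computation gives
$$\nabla_x\psi=2(x-Kay+2Kb^3Jy),\qquad\nabla_y\psi=-2K(ax+2b^3Jx),$$
$$
\nabla_x\psi\wedge\nabla_y\psi=-4Kb\,\big[\,2b^2(|x|^2-2Kb^4)+Ka^2(1-4b^2)\,\big].\tag{4.3}
$$

Suppose that $z\in Q$ and that the restriction of $\psi$ to (4.1) has a critical point at $\zeta=0$. Both gradients are then orthogonal to $e$, so (4.3) vanishes. By (4.2), $b=0$. Thus $y=ax/|x|^2$, and
$$\nabla_x\psi=2(1-Ka^2/|x|^2)\,x$$
is a nonzero multiple of $x$. Hence $e$ is orthogonal to both $x$ and $y$. Along the line, $|x|^2$ becomes $|x|^2+s^2$, $a$ becomes $a+st$, and $b$ becomes a linear form in $(s,t)$. So
$$\psi(z+\zeta e)=\psi(z)+s^2-2Kast+O(|\zeta|^4),$$
and the Laplacian at the critical point equals $2$.

By compactness of $Q\times S^1$, there is $\Lambda>0$ such that $\Delta_\zeta\psi+\Lambda|\nabla_\zeta\psi|^2>0$ at all points of $Q$ and for all $e$. Thus $e^{\Lambda\psi}$ is $E$-subharmonic near $Q$, and
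$$v_K=\max(e^{\Lambda\psi}-e^\Lambda,\,0)$$
is $E$-subharmonic on $\Omega$. It vanishes off $Q$. It is positive at a fixed real point $x_0$ with $|x_0|^2=5/4$.

For $k\ge2$, let $D_k\subset\mathbb R^2$ be the disc with centre $c_k=(k^{-1},k^{-2})$ and radius $k^{-3}$. A real line meeting infinitely many $D_k$ would pass through $0$ with slope $0$, and that line meets none of them. So every real line meets only finitely many $D_k$.

By (4.2), choose $K_k$ so large that $v_{K_k}(z-ic_k)=0$ unless $y\in D_k$. Set
$$u(z)=\sum_{k\ge2}k\,\frac{v_{K_k}(z-ic_k)}{v_{K_k}(x_0)}.$$
On each line (4.1), the imaginary part runs through a real line, so only finitely many summands are nonzero. Hence $u$ is $E$-subharmonic. But $u(x_0+ic_k)\ge k$ and $c_k\to0$. ∎

For $N=2$, the uniform measure on this $E$ satisfies (1.1) with $\beta=1=p-1$. So Theorem B is false if equality is allowed in the condition $\beta>p-1$.

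## 5. The harmonic–subharmonic problem: proof of Theorem D

Like Wiegerinck's example [W], ours is a series of products
$$u(z,w)=\sum_{k\ge1}f_k(z)g_k(w).\tag{5.1}$$
Here the $f_k$ are harmonic and change sign. We arrange that $g_k$ and $g_{k+1}-g_k$ are subharmonic, and that any negative coefficient $f_k(z)$ is outweighed by $f_{k+1}(z)$.

### The functions $g_k$

Let $\delta_1=1$ and $0<\delta_{k+1}\le\delta_k/2$. The exact values are chosen below. Define finite sets
$$Z_0=\{0\},\qquad Z_k=Z_{k-1}\cup(Z_{k-1}+\delta_k).$$
By induction, distinct points of $Z_k$ are at least $\delta_k$ apart. So the intervals $[a,a+\delta_k]$, $a\in Z_{k-1}$, are disjoint, and their endpoints form $Z_k$. Put
$$
g_k(s+it)=\frac{\delta_k}{\pi}\cosh\frac{\pi s}{\delta_k}\,\sin\frac{\pi(t-a)}{\delta_k}\qquad\text{if }t\in[a,a+\delta_k],\ a\in Z_{k-1},
$$
and $g_k=0$ elsewhere.

The function $g_k$ is continuous, nonnegative, and harmonic off the lines $t\in Z_k$. Across each of these lines, $\partial_tg_k$ jumps upward by $\cosh(\pi s/\delta_k)$. Thus $\Delta g_k$ is $\cosh(\pi s/\delta_k)$ times length measure on $\{t\in Z_k\}$. These measures increase with $k$. Therefore
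$$g_k\ \text{ and }\ g_{k+1}-g_k\ \text{ are subharmonic on }\mathbb C.\tag{5.2}$$

Put $L_k=\cosh(\pi k/\delta_k)$ and $\eta_k=2^{-k}/L_k$. On $\{|s|\le k\}$, the function $g_k$ is $L_k$-Lipschitz and
$$0\le g_k(s+it)\le L_k\min\{1,\operatorname{dist}(t,Z_k)\}.\tag{5.3}$$

### The functions $f_k$

We use Arakelian's theorem (see [RR]). Let $F\subset\mathbb C$ be closed, and suppose that its complement in the Riemann sphere is connected and locally connected at $\infty$. Then every function continuous on $F$ and holomorphic in its interior is a uniform limit on $F$ of entire functions.

We choose inductively the numbers $\delta_k$ and entire functions $\varphi_k$ that are real on $\mathbb R$, and we set $f_k=\operatorname{Re}\varphi_k$. Start with $\varphi_1(z)=z$. Given $\delta_k$ and $\varphi_k$, choose $\delta_{k+1}\le\delta_k/2$ so small that
$$2\delta_{k+1}L_k\max_{|z|\le k}|f_k(z)|\le2^{-k}.\tag{5.4}$$
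This determines $\eta_{k+1}<1$. Put $M_k=1+\pi k/\delta_{k+1}$.

Arakelian's theorem applies to
$$F=\{\operatorname{Re}\zeta\le0\}\cup\{\eta_k/2\}\cup\{\operatorname{Re}\zeta\ge\eta_k\}.$$
Let $H_k$ be an entire function that is within $\eta_{k+1}$ of $M_k+1-\zeta$, of $-1$, and of $2\eta_{k+1}$ on these three pieces respectively. Replacing $H_k(\zeta)$ by $\frac12\big(H_k(\zeta)+\overline{H_k(\bar\zeta)}\big)$, we may assume that it is real on $\mathbb R$. Set $\varphi_{k+1}=H_k\circ\varphi_k$. Then for every $z$,
$$f_k(z)\le0\ \Longrightarrow\ f_{k+1}(z)\ge M_k+|f_k(z)|,\tag{5.5}$$
$$f_k(z)\ge\eta_k\ \Longrightarrow\ \eta_{k+1}\le f_{k+1}(z)\le3\eta_{k+1}.\tag{5.6}$$

### Harmonicity in $z$

Fix $w=s+it$. If only finitely many $g_j(w)$ are nonzero, then (5.1) is a finite sum of harmonic functions.

Otherwise, for every $k$ there is $j>k$ with $g_j(w)\ne0$. Then $t$ is within $\delta_j$ of $Z_{j-1}$, so
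$$\operatorname{dist}(t,Z_k)\le\delta_{k+1}+\dots+\delta_j\le2\delta_{k+1}.$$
By (5.3) and (5.4), $|f_k(z)g_k(w)|\le2^{-k}$ whenever $k\ge\max(|z|,|s|)$. The series converges locally uniformly in $z$, so $u(\cdot,w)$ is harmonic.

### Subharmonicity in $w$

Fix $z$ and write $f_j$ for $f_j(z)$. If $0<f_j<\eta_j$ for every $j$, then all terms of (5.1) are subharmonic. Otherwise, let $k$ be the first index with $f_k\notin(0,\eta_k)$.

- If $f_k\ge\eta_k$, then (5.6) gives $\eta_j\le f_j\le3\eta_j$ for all $j>k$. Again all terms are subharmonic.
- If $f_k\le0$, then (5.5) gives $f_{k+1}\ge1+|f_k|$, and (5.6) gives $\eta_j\le f_j\le3\eta_j$ for all $j>k+1$. Every coefficient except $f_k$ is positive. By (5.2), the sum
$$f_kg_k+f_{k+1}g_{k+1}=|f_k|\,(g_{k+1}-g_k)+(f_{k+1}-|f_k|)\,g_{k+1}$$
is subharmonic.

In every case, all sufficiently long partial sums are subharmonic, and $0<f_jL_j\le3\cdot2^{-j}$ for large $j$. By (5.3) and the Lipschitz bound on $g_j$, the series converges locally uniformly to a locally Lipschitz subharmonic function of $w$.

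### Unboundedness

We have $H_j(0)>1$ and $H_j(\eta_j/2)<0$. So every number in $[0,\eta_{j+1})$ has a preimage under $H_j$ in $(0,\eta_j)$. Pulling $0$ back successively through $H_{k-1},\dots,H_1$, we find $x_k\in[0,1]$ with
$$0<f_j(x_k)<\eta_j\quad(j<k),\qquad f_k(x_k)=0.$$
By (5.5) and (5.6), all $f_j(x_k)$ are nonnegative and $f_{k+1}(x_k)\ge M_k$. Therefore
$$u(x_k,\,i\delta_{k+1}/2)\ge M_k\,g_{k+1}(i\delta_{k+1}/2)=M_k\delta_{k+1}/\pi>k.$$
These points lie in a fixed compact set, so $u$ is not locally bounded above. ∎

## 6. Proof of Theorem E

We use the harmonic-measure geometry of the classical cross theorems of Bernstein and Siciak.

It suffices to bound a sequence $(u_j)$ from the family near a given point. Take that point to be the origin, and rescale so that the unit balls $B_1\subset\mathbb C^N$ and $B_2\subset\mathbb C^M$ have closures in $D$ and $G$. Define
$$A_{1,k}=\{z\in B_1:\ u_j\le k\text{ on }\{z\}\times\overline{B_2}\text{ for all }j\},$$
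and define $A_{2,k}\subset B_2$ symmetrically. These sets are Borel, because maximizing an upper semicontinuous function over a compact factor preserves upper semicontinuity. By hypothesis they increase to $B_1$ and $B_2$. Fix $k$ such that, for $i=1,2$, the volume of $B_i\setminus A_{i,k}$ is less than half that of $\frac12B_i$.

Let $z_i\in\frac12B_i$. By averaging over $v_i\in\frac12B_i$, we find $v_i$ and a compact set $F_i\subset\partial\mathbb D$ of normalized length greater than $1/2$ such that $z_i+\zeta v_i\in A_{i,k}$ for all $\zeta\in F_i$. Let $h_i$ be holomorphic on the unit disc $\mathbb D$, with real part the Poisson integral of $\mathbf 1_{F_i}$. The analytic set
$$\Gamma=\{\zeta\in\mathbb D^2:h_1(\zeta_1)+h_2(\zeta_2)=h_1(0)+h_2(0)\}$$
contains $0$ and has no isolated points. Since $\operatorname{Re}h_i\le1$, on $\Gamma$ we have
$$\operatorname{Re}h_i(\zeta_i)\ge\operatorname{Re}\big(h_1(0)+h_2(0)\big)-1>0\qquad(i=1,2).$$

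Now $\operatorname{Re}h_i$ tends to $0$ at every point of $\partial\mathbb D\setminus F_i$. So every limit point of $\Gamma$ on the boundary of $\mathbb D^2$ lies in $(F_1\times\overline{\mathbb D})\cup(\overline{\mathbb D}\times F_2)$. On that set, the plurisubharmonic function $u_j(z_1+\zeta_1v_1,\,z_2+\zeta_2v_2)$ is at most $k$. The maximum principle on $\Gamma$ gives $u_j(z_1,z_2)\le k$. Thus $u_j\le k$ on $\frac12B_1\times\frac12B_2$ for all $j$. ∎
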